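\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\id}{\operatorname{id}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[A converse to Tan Lei's theorem]{A converse to Tan Lei's theorem and the rigidity of limit models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Misiurewicz points are the only points about which the Mandelbrot set is asymptotically self-similar with a nowhere dense limit model having finitely many complementary components. The limit model, taken up to real linear maps, determines the point up to complex conjugation. Similarly, the limit model of a filled Julia set at a single repelling periodic point determines a non-exceptional polynomial up to intertwining and complex conjugation. In particular, so does the $C^1$-type of any open piece of the filled Julia set which meets the Julia set. No expansion or local connectivity is assumed.
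\end{abstract}

\maketitle

\section{Introduction and presentation of results}

Under repeated magnification at a suitable point, many of the sets that occur in complex dynamics settle down to a fixed picture. A closed set $X\subseteq\C$ is \emph{asymptotically self-similar} about $x$ when there is a complex number $\lambda$ with $|\lambda|>1$ such that
$$
\lambda^n(X-x)\ \longrightarrow\ L
$$
for some closed set $L$, called the \emph{limit model}. By the linearization theorem of Koenigs, the filled Julia set $K_f$ of a polynomial $f$ has this property at each repelling periodic point. Tan Lei proved in \cite{T} that the Mandelbrot set $M$ has it at each \emph{Misiurewicz point}, i.e.\ at each $c$ for which the critical point of $Q_c(z)=z^2+c$ is pre-periodic but not periodic. Her work was extended by J. Rivera-Letelier (\cite{RL}) and recast in terms of rescaling limits by T. Kawahira (\cite{K}). In these results the dynamics is given and the picture is derived. Here we go in the other direction, and ask what one limit model reveals about the point and about the map.

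This is the one-point version of a much studied rigidity problem. G. Levin showed in \cite{Le} that the local holomorphic symmetries of a Julia set which is not smooth form a discrete family, and with F. Przytycki he used this to compare rational maps with the same Julia set (\cite{LP}). R. Dujardin, C. Favre and T. Gauthier asked in \cite{DFG} whether a local biholomorphism between two Julia sets must come from an algebraic relation between the maps, and Z. Ji and J. Xie widened the question to $C^1$-diffeomorphisms, cf.\ Question 1.1 in \cite{JX}. For polynomials the holomorphic question has an affirmative answer when the Julia set is disconnected or locally connected; see \cite{JX}, which builds on \cite{DFG} and on work of Y. Luo (\cite{Lu}). Luo also proved, by way of Tan Lei's theorem, that $M$ has no non-trivial local conformal symmetries. The $C^1$-question is answered in \cite{JX} under either of two additional hypotheses: that the diffeomorphism matches the classes of two non-atomic ergodic measures with positive Lyapunov exponent, or that the non-conical points of one of the maps form a set of Hausdorff dimension zero. In all these results a map between the two sets is given on an open set.

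Our first result is a converse to Tan Lei's theorem. Let $G_M$ be the Green function of $M$. We show in Theorem \ref{converse} that for $c\in M$ the following are equivalent.
\begin{enumerate}
\item[a)] $c$ is a Misiurewicz point.
\item[b)] $M$ is asymptotically self-similar about $c$, and the limit model is nowhere dense with finitely many complementary components.
\item[c)] $M$ is asymptotically self-similar about $c$, the limit model is nowhere dense, and $G_M$ does not vanish to infinite order at $c$.
\item[d)] For some $\lambda$ with $|\lambda|>1$, positive multiples of the functions $G_M(c+\lambda^{-n}z)$ converge locally uniformly on $\C$ to a non-zero function.
\end{enumerate}
Some restriction on the limit model is needed in b), since at the Feigenbaum point the magnifications of $M$ converge to the whole plane (\cite{Ly}). We do not know if it suffices to assume that the limit model is nowhere dense.

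Next we show that a limit model identifies its point among \emph{all} points of $M$, even when it is only known up to a real linear map. If $L$ is the limit model at a Misiurewicz point $c$, with scale $\lambda$, and
$$
\lambda^nA^{-1}(M-c')\ \longrightarrow\ L
$$
for some $c'\in\C$ and some invertible real linear map $A$, then $c'=c$ or $c'=\overline c$. See Theorem \ref{mandel}. Thus a local homeomorphism of the plane which preserves $M$ can have an invertible derivative at a Misiurewicz point only when it fixes that point or takes it to its complex conjugate.

There are corresponding results in the dynamical plane. Call a polynomial \emph{exceptional} when it is conjugate to $z^d$ or to plus or minus a Chebyshev polynomial. Call two polynomials $f$ and $g$ \emph{intertwined} when there are $a,b\geq1$ and an irreducible algebraic curve in $\mathbb P^1\times\mathbb P^1$, neither horizontal nor vertical, which is invariant under $f^a\times g^b$. Let $f$ be non-exceptional, and let $L$ be the limit model of $K_f$ at a repelling periodic point with multiplier $\lambda$. We show in Theorem \ref{julia} that if
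$$
\lambda^nA^{-1}(K_g-q)\ \longrightarrow\ L
$$
for some polynomial $g$ and some point $q$, then $q$ is pre-periodic and $f$ is intertwined with $g$ or with its complex conjugate $\overline g$. It follows that the conclusion of Ji and Xie in the $C^1$-case holds for all non-exceptional polynomials, including those with Cremer points or Siegel disks and those that are infinitely renormalizable, and that differentiability at one repelling periodic point is enough. Unlike them we require that the filled Julia sets correspond. This is automatic for a homeomorphism of the whole plane which matches the Julia sets.

The idea of extracting a functional equation from Levin's theorem goes back to \cite{LP}. It is used in \cite{DFG} to recognise pre-periodic points under an expansion hypothesis, and in \cite{JX} to produce conjugate horseshoes; Section \ref{secjulia} follows the latter scheme. In those papers the necessary normal families come from expansion or from invariant measures. We obtain them from the limit model itself: Harnack's inequality in its complement bounds the Green function from below, much as in a John domain (\cite{CJY}). This gives one convergent subsequence of rescaled iterates, and a trapping argument then controls all later scales.

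\section{Limit models and local symmetries}

All polynomials have degree at least two. We write $J_f=\partial K_f$ for the Julia set of $f$ and $G_f$ for its Green function. Thus $G_f\circ f=(\deg f)G_f$, and $G_f$ vanishes on $K_f$ and is positive and harmonic elsewhere. It depends continuously on the point and on the polynomial, the degree being fixed. We set $\D_r=\{|z|<r\}$ and $\D=\D_1$, and we count lines as circles. The letters $A$ and $B$ denote invertible real linear maps of $\C$. We refer to \cite{Mi} for the basic facts of complex dynamics.

\subsection{Limit models}

For closed sets we write $X_n\to L$ when each point of $L$ is the limit of a sequence $x_n\in X_n$, and each point outside $L$ has a neighbourhood which meets only finitely many of the $X_n$. Note that $\lambda L=L$ when $\lambda^nA^{-1}(X-x)\to L$.

\begin{lemma}\label{diff}
Let $h:U\to V$ be a homeomorphism of open sets with $h(X\cap U)=Y\cap V$. Assume that $h$ is differentiable at $x$ with invertible derivative $A$. If $|\lambda|>1$ and $\lambda^n(X-x)\to L$, then $\lambda^nA^{-1}(Y-h(x))\to L$.
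\end{lemma}
\begin{proof}
The maps $z\mapsto\lambda^nA^{-1}\left(h(x+\lambda^{-n}z)-h(x)\right)$ and their inverses converge to the identity, uniformly on compact sets.
\end{proof}

Let $p$ be a repelling periodic point of $f$, with period $k$ and multiplier $\lambda$. A \emph{Poincar\'e function} at $p$ is an entire function $P$ such that $P(0)=p$, $P'(0)\neq0$ and $f^k(P(z))=P(\lambda z)$. Its critical values lie in the forward orbits of the critical values of $f$, and it is onto when $f$ is non-exceptional. The second assertion in the next lemma is due to Eremenko and Levin, \cite{EL}.

\begin{lemma}\label{poincare}
Set $L=P^{-1}(K_f)$. Then $\lambda^nP'(0)^{-1}(K_f-p)\to L$, and $\C\backslash L$ is non-empty and has finitely many components.
\end{lemma}
\begin{proof}
The first assertion follows from Lemma \ref{diff} since $\lambda L=L$. The subharmonic function $v=G_f\circ P$ is non-zero, and it has finite order because $v(\lambda z)=(\deg f)^kv(z)$. Hence $\{v>0\}$ has finitely many components by the Denjoy--Carleman--Ahlfors theorem.
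\end{proof}

By a theorem of Fatou, \S56 in \cite{F}, a Julia set which agrees with a smooth arc in some open set is a circle or an arc of a circle. A polynomial with such a Julia set is exceptional. This gives the following.

\begin{lemma}\label{cones}
Let $f$ be non-exceptional and let $\Phi$ be a non-constant entire function. Then $\Phi^{-1}(K_f)$ is not the plane, a half-plane, a line or a half-line.
\end{lemma}

We use Tan Lei's theorem in the following form, cf.\ \cite{T} and Lemma 1 in \cite{K}.

\begin{thm}\label{tan}
Let $c$ be a Misiurewicz point, and let $p=Q_c^l(c)$ be periodic with period $k$ and multiplier $\lambda$. Then $|\lambda|>1$, and there is a Poincar\'e function $P$ at $p$ such that
$$
Q_{c+\lambda^{-n}z}^{\,l+nk}\left(c+\lambda^{-n}z\right)\ \to\ P(z)
$$
locally uniformly on $\C$, and $\lambda^n(M-c)\to P^{-1}(K_{Q_c})$.
\end{thm}

\subsection{Maps of type $A$}

Let $D$ be a disk centered at $0$. A map $\Psi:D\to\C$ is \emph{of type $A$} when $\Psi=\Phi\circ A\circ\chi$, where $\chi$ is univalent on $D$ and $\Phi$ is holomorphic on $A\chi(D)$. Such a map is real analytic. If it is not constant it is open, and it is a local diffeomorphism outside a discrete set. Since $A$ commutes with real scalars, we can arrange that $\chi(0)=0$ and $|\chi'(0)|=1$ by composing $\Phi$ with a complex affine map.

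\begin{lemma}\label{compact}
\begin{enumerate}
\item[a)] A locally bounded sequence of maps $\Psi_n$ of type $A$ has a subsequence which converges locally in $C^1$ to a map $\Psi$ of type $A$. If $\Psi$ is not constant, $V\subseteq D$ is open and $z\in V$, then $\Psi(z)\in\Psi_n(V)$ for all large $n$ in the subsequence.
\item[b)] Let $\gamma$ be a compact connected subset of an open set $V\subseteq D$. There is a constant $C$ such that
$$
\max_\gamma\, (h\circ A\circ\chi)\leq C\min_\gamma\, (h\circ A\circ\chi)
$$
whenever $\chi$ is univalent on $D$ and $h$ is positive and harmonic on $A\chi(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Koebe's theorem a sequence of normalised univalent maps $\chi_n$ has a subsequence which converges to a univalent map $\chi$. Each compact subset of $A\chi(V)$ is then eventually contained in $A\chi_n(V')$ for a fixed relatively compact subset $V'$ of $V$. Hence a) follows from the theorems of Montel and Hurwitz, and b) follows by contradiction from Harnack's inequality.
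\end{proof}

\subsection{Discreteness and algebraicity}

We need two theorems from the literature. In the first, the holomorphic case is due to Levin, \cite{Le}, and the real analytic case to Ji and Xie. See Theorems 3.1 and 3.2 in \cite{JX}.

\begin{thm}\label{levin}
Let $g$ be a non-exceptional polynomial and $U$ a disk which meets $J_g$. Let $\sigma_n:U\to\C$ be injective real analytic maps such that $\sigma_n^{-1}(J_g)=J_g\cap U$ and $\sigma_n\to\id$ in the $C^1$-topology. Assume that the $\sigma_n$ are holomorphic, or that $J_g$ is not contained in a circle. Then $\sigma_n=\id$ for all large $n$.
\end{thm}

The second is Theorem 2.1 of \cite{JX}, which extends a theorem of Inou, \cite{I}.

\begin{thm}\label{inou}
Let $f$ and $g$ be polynomials. Let $U'\subseteq U$ be open sets such that $U$ is connected, $f(U')\subseteq U$, and $f|_{U'}$ is non-injective and has a repelling fixed point. If $h:U\to\C$ is non-constant and holomorphic, and $h\circ f=g\circ h$ on $U'$, then the graph of $h$ is contained in an irreducible algebraic curve which is invariant under $f\times g$.
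\end{thm}

We say that the pair $(g,A)$ is \emph{admissible} when $g$ is non-exceptional, and either $A$ is complex linear or $J_g$ is not contained in a circle.

\begin{lemma}\label{isolated}
Let $(g,A)$ be admissible, and let $\Psi_n$ and $\Psi$ be maps of type $A$ on $D$ such that $\Psi_n\to\Psi$ locally uniformly. Assume that $\Psi_n^{-1}(K_g)=\Psi^{-1}(K_g)$ for all $n$, and that this set is neither empty nor all of $D$. Then $\Psi_n=\Psi$ for all large $n$.
\end{lemma}
\begin{proof}
The map $\Psi$ is not constant, and its image meets $J_g$. Since $J_g$ is perfect, $\Psi$ has a local inverse $\psi$ on a neighbourhood of a small closed disk $\overline U$ centered at a point of $J_g$. By Lemma \ref{compact} the maps $\sigma_n=\Psi_n\circ\psi$ converge to the identity in $C^1(U)$, so they are injective for large $n$. They satisfy $\sigma_n^{-1}(K_g)=K_g\cap U$, and hence $\sigma_n^{-1}(J_g)=J_g\cap U$. By Theorem \ref{levin} we have $\Psi_n=\Psi$ on $\psi(U)$ for large $n$, and then on $D$ by analyticity.
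\end{proof}

\section{The points of asymptotic self-similarity}\label{secpoints}

To treat the dynamical plane and the parameter plane at the same time, consider polynomials $f_t$ of a fixed degree $d$ and a point $a(t)\in\C$, both depending holomorphically on $t$ in a neighbourhood of a closed disk centered at $0$. For $t$ in this disk set
$$
u(t)=G_{f_t}(a(t)),\qquad X=\{t:\ u(t)=0\},\qquad g=f_0 .
$$
Then $u$ is continuous, and harmonic where it is positive. We assume that $u(0)=0$, and we call $u$ \emph{flat} when $u(t)=O(|t|^N)$ for every $N$.

Fix $\lambda$ with $|\lambda|>1$ and a map $A$ such that $(g,A)$ is admissible. Set $T_nz=A(\lambda^{-n}z)$. Throughout this section we assume that one of the following two conditions holds.
\begin{enumerate}
\item[S1)] $T_n^{-1}(X)\to L$, and each compact subset of the interior of $K_g$ is contained in $K_{f_t}$ for all small $t$.
\item[S2)] There are numbers $\kappa_n>0$ such that $\kappa_n\,u\circ T_n$ converges locally uniformly on $\C$ to a non-zero function $v$. In this case we set $L=\{v=0\}$.
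\end{enumerate}
The second requirement in S1) is automatic when $f_t$ does not depend on $t$, and when $K_g$ has no interior.

\begin{lemma}\label{nonflat}
We have $\lambda L=L$. The function $u$ is not flat when S2) holds, nor when S1) holds and $\C\backslash L$ is non-empty with finitely many components.
\end{lemma}
\begin{proof}
Assume S2). Then $v(z/\lambda)=\lim_n\kappa_nu(T_{n+1}z)$. Taking a point $z_0$ with $v(z_0)>0$, we see that $\kappa_n/\kappa_{n+1}$ converges to a number $\theta$, and then that $v(z/\lambda)=\theta v(z)$ for all $z$. Since $v\neq0$ we have $\theta>0$. Hence $\lambda L=L$ and $u(T_{n+1}z_0)/u(T_nz_0)\to\theta$, so $u$ is not flat.

Assume S1). Then $\lambda L=L$, and $\lambda$ permutes the components of $\C\backslash L$. Under the stated hypothesis there are a component $\Omega$ and a $j\geq1$ with $\lambda^j\Omega=\Omega$. Choose $z_0\in\Omega$ and a path in $\Omega$ from $z_0$ to $\lambda^{-j}z_0$. A fixed neighbourhood of this path is disjoint from $T_n^{-1}(X)$ for all large $n$. By Lemma \ref{compact} b), applied on a large disk,
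$$
u(T_{n+j}z_0)\geq C^{-1}u(T_nz_0)>0
$$
for these $n$. Hence $u$ is not flat.
\end{proof}

\subsection{Rescaling limits}

For large $n$ and all $m\geq0$ define $F_{n,m}:\D\to\C$ by
$$
F_{n,m}(z)=f_{T_nz}^{\,m}\left(a(T_nz)\right).
$$
These maps are of type $A$, and they satisfy
\begin{align}
G_{f_{T_nz}}\left(F_{n,m}(z)\right)&=d^mu(T_nz),\label{green}\\
F_{n+j,m+k}(z)&=f_{T_{n+j}z}^{\,k}\left(F_{n,m}(\lambda^{-j}z)\right).\label{shift}
\end{align}
A \emph{rescaling limit} is a locally uniform limit on $\D$ of maps $F_{n_i,m_i}$ with $n_i\to\infty$. A locally uniform limit of rescaling limits is again a rescaling limit. Since the normalisation of $z\mapsto\lambda^{-n}z$ is a rotation, each rescaling limit has the form
\begin{equation}\label{form}
\Psi(z)=\Phi\left(A(\zeta z)\right)
\end{equation}
with $\Phi$ holomorphic and $|\zeta|=1$. Note that $\Psi(0)\in K_g$. Let $\mathcal Z$ be the set of rescaling limits whose image is not contained in $K_g$.

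\begin{lemma}\label{preimage}
Let $\Psi\in\mathcal Z$. Then $\Psi^{-1}(K_g)=L\cap\D$. Furthermore, $\Psi$ is isolated in $\mathcal Z$, and $z\mapsto g^k(\Psi(\lambda^{-j}z))$ belongs to $\mathcal Z$ for all $j,k\geq0$.
\end{lemma}
\begin{proof}
Let $\Psi=\lim_iF_{n_i,m_i}$. By (\ref{green}),
$$
G_g\circ\Psi=\lim_i d^{m_i}\,u\circ T_{n_i}
$$
locally uniformly on $\D$. When S2) holds, $v$ does not vanish identically on $\D$ because $\lambda L=L$. Hence $G_g\circ\Psi$ is a multiple of $v$, and the multiple is not zero. This proves the first assertion in that case.

Assume S1). A point $z\in L\cap\D$ is a limit of zeros of the functions $u\circ T_{n_i}$, so $\Psi(z)\in K_g$. Let $z\in\D\backslash L$, and suppose that $\Psi(z)\in K_g$. The functions $u\circ T_{n_i}$ are eventually positive on a fixed neighbourhood of $z$, so Lemma \ref{compact} b) shows that $G_g\circ\Psi$ vanishes near $z$. Since $\Psi$ is open, $\Psi(z)$ is an interior point of $K_g$. It follows from the second requirement in S1) that $T_{n_i}z\in X$ for all large $i$, which contradicts that $z\notin L$.

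That $\Psi$ is isolated follows now from Lemma \ref{isolated}. The last assertion follows from (\ref{shift}) and the identity $\lambda L=L$.
\end{proof}

\begin{lemma}\label{fixed}
Assume that $u$ is not flat. There are $\Psi\in\mathcal Z$ and $j,k\geq1$ such that
\begin{equation}\label{equation}
g^k\left(\Psi(\lambda^{-j}z)\right)=\Psi(z),\qquad z\in\D .
\end{equation}
\end{lemma}
\begin{proof}
The numbers $s_n=\sup_{\D}u\circ T_n$ are positive and decrease to $0$. Since $u$ is not flat, there is a $\theta\in\,]0,1[$ such that $b_n=\theta^{-n}s_n$ is unbounded. Note that $b_{n+1}\leq\theta^{-1}b_n$. For each large $N$ choose $N'>N$ with $b_{N'}>\theta^{-N}b_N$, and let $n$ be an index in $[N,N']$ where $b_n$ is smallest. Then $b_{N'}\leq\theta^{-(N'-n)}b_N$, so $N'-n>N$. Consequently
$$
s_{n+j}\geq\theta^js_n,\qquad 0\leq j\leq N .
$$
Choose $m$ such that $1\leq d^ms_n<d$. By (\ref{green}) the maps $F_{n,m}$ obtained in this way are uniformly bounded. Let $\Theta$ be a limit of a subsequence as $N\to\infty$. The numbers
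$$
r_j=\sup_{z\in\D}G_g\left(\Theta(\lambda^{-j}z)\right),\qquad j\geq1,
$$
tend to $0$ and satisfy $r_j\geq\theta^j$. In particular $\Theta\in\mathcal Z$, and $r_{j+1}\geq\frac\theta2r_j$ for infinitely many $j$.

For each such large $j$ choose $k_j$ with $1\leq d^{k_j}r_j<d$, and set $\Psi_j(z)=g^{k_j}(\Theta(\lambda^{-j}z))$. These maps belong to $\mathcal Z$ and are uniformly bounded, and the maximum of $G_g\circ\Psi_j$ over $\{|z|\leq|\lambda|^{-1}\}$ is at least $\theta/2$. A subsequence therefore converges to an element $\Psi$ of $\mathcal Z$. By Lemma \ref{preimage} this subsequence is eventually constant. Since $k_j\to\infty$, there are $j<j'$ with $k_j<k_{j'}$ and $\Psi_j=\Psi_{j'}=\Psi$. This is (\ref{equation}) with the exponents $j'-j$ and $k_{j'}-k_j$.
\end{proof}

\subsection{Trapping the orbit}

Lemma \ref{fixed} concerns a subsequence of the scales, which may be very sparse. The next proof shows that once the maps $F_{n,m}$ have come close to $\Psi$, they cannot get away.

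\begin{thm}\label{main}
Let $(g,A)$ be admissible, assume S1) or S2), and assume that $u$ is not flat. Then $g^m(a(0))$ is a repelling periodic point of $g$ for some $m$. Furthermore, there are a non-constant entire function $\Phi$ and a number $\zeta$ with $|\zeta|=1$ such that
$$
\Phi^{-1}(K_g)=A(\zeta L).
$$
\end{thm}
\begin{proof}
Let $\Psi$, $j$ and $k$ be as in Lemma \ref{fixed}. Equation (\ref{equation}) extends $\Psi$ to a real analytic map on $\C$ with $\Psi^{-1}(K_g)=L$. The function $\Phi$ from (\ref{form}) is then real analytic on $\C$ and holomorphic near $0$, hence entire. This proves the last assertion.

The point $b=\Psi(0)$ is fixed by $g^k$. Near $0$ the quantity $|\Psi(z)-b|$ is comparable to $|z|^e$ for some $e\geq1$. Since $g^{ik}(\Psi(z))=\Psi(\lambda^{ij}z)$, it follows that $|(g^{ik})'(b)|$ is comparable to $|\lambda|^{ije}$, uniformly in $i$. Hence $b$ is repelling.

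Let $\|\cdot\|$ denote the supremum norm on $\{|z|\leq|\lambda|^{-1}\}$. By (\ref{shift}) and (\ref{equation}) there is a constant $C$ such that
\begin{equation}\label{estimate}
\sup_{\D}\left|F_{n+j,m+k}-\Psi\right|\leq C\left(\|F_{n,m}-\Psi\|+|\lambda|^{-n}\right)
\end{equation}
whenever $\|F_{n,m}-\Psi\|\leq1$. Choose $\epsilon\in\,]0,1[$ so small that
\begin{enumerate}
\item[i)] $\Psi$ is the only rescaling limit $\Theta$ with $\sup_{\D}|\Theta-\Psi|\leq C\epsilon$, and
\item[ii)] $b$ is the only point whose forward orbit under $g^k$ stays within distance $\epsilon$ of $b$.
\end{enumerate}
We can arrange i) by Lemma \ref{preimage}, because a rescaling limit close to $\Psi$ belongs to $\mathcal Z$. We claim that there is an $N$ such that
\begin{equation}\label{trap}
n\geq N,\ \ \|F_{n,m}-\Psi\|\leq\epsilon\quad\Rightarrow\quad\|F_{n+j,m+k}-\Psi\|\leq\epsilon .
\end{equation}
If not, there are counterexamples $(n_i,m_i)$ with $n_i\to\infty$. By (\ref{estimate}) and Lemma \ref{compact}, a subsequence of $F_{n_i+j,m_i+k}$ converges to a rescaling limit $\Theta$ with $\sup_{\D}|\Theta-\Psi|\leq C\epsilon$ and $\|\Theta-\Psi\|\geq\epsilon$. This contradicts i).

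Since $\Psi$ is a rescaling limit, there is a pair $(n,m)$ which satisfies the hypothesis of (\ref{trap}). By induction, $\|F_{n+ij,m+ik}-\Psi\|\leq\epsilon$ for all $i\geq0$. Evaluating at $z=0$ we get
$$
\left|g^{m+ik}(a(0))-b\right|\leq\epsilon,\qquad i\geq0,
$$
and then $g^m(a(0))=b$ by ii).
\end{proof}

\section{The limit models of a filled Julia set}\label{secjulia}

\subsection{Affinely equivalent limit models}

\begin{prop}\label{core}
Let $f$ be non-exceptional, let $P$ be a Poincar\'e function at a repelling periodic point $p$ of $f$, and set $L=P^{-1}(K_f)$. Let $(g,B)$ be admissible with $\det B>0$. Assume that $\Phi^{-1}(K_g)=B(L)$ for a non-constant entire function $\Phi$. Then $B$ is complex linear, and $f$ and $g$ are intertwined.
\end{prop}

The proof uses two contractions of $L$ along which Harnack's inequality can be iterated. We call a point \emph{post-critical} when it lies in the forward orbit of a critical value.

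\begin{lemma}\label{ifs}
Assume that $p$ is not post-critical. There are disks $D_0\subseteq D$ centered at $0$ with $\overline{D_0}\subseteq D$, univalent maps $\phi_0,\phi_1:D\to D_0$ with disjoint images, a number $e\geq1$ and a non-empty finite set $E\subseteq D\backslash L$ such that
\begin{enumerate}
\item[i)] $P$ is injective on $D_0$,
\item[ii)] $f^e\circ P\circ\phi_i=P$ on $D$, and hence $\phi_i^{-1}(L)=L\cap D$, for $i=0,1$, and
\item[iii)] each point of $\phi_0(E)\cup\phi_1(E)$ can be joined to a point of $E$ by a path in $D\backslash L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega_1,\dots,\Omega_s$ be the components of $\C\backslash L$. Replacing $f$ by an iterate, we may assume that $p$ is fixed and that its multiplier $\lambda$ preserves each $\Omega_i$. Since $p$ is not critical it has a preimage $p_1\neq p$. Choose $w$ with $P(w/\lambda)=p_1$. Then $w\neq0$ and $P(w)=p$, and $P'(w)\neq0$ because $p$ is not post-critical. For small $r$ there is therefore a univalent map $\tau$ on $\D_r$ such that $P\circ\tau=P$ and $|\tau-w|<|w|/2$.

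Choose $z_i\in\Omega_i$ and a path $\gamma_i$ in $\Omega_i$ from $z_i$ to $z_i/\lambda$. After scaling by a power of $\lambda$, the path connected set $\Gamma_i=\bigcup_{n\geq0}\lambda^{-n}\gamma_i$ lies in $\Omega_i\cap\D_r$. Then $\tau(\Gamma_i)$ lies in some $\Omega_{i'}$. Let $\delta_i$ be a path in $\Omega_{i'}$ from $\tau(z_i)$ to $z_{i'}$. Let $D$ be a disk centered at $0$ which contains $\D_r$, $\tau(\D_r)$ and all the $\delta_i$. Choose $N\geq1$ so large that $D_0=\lambda^{-N}D$ is contained in $\D_r\cap\D_{|w|/2}$ and satisfies i). Set
$$
\phi_0(z)=\lambda^{-2N}z,\qquad \phi_1(z)=\lambda^{-N}\tau\left(\lambda^{-N}z\right),\qquad E=\{z_1,\dots,z_s\}.
$$
The two images are disjoint subsets of $D_0$, and ii) holds with $e=2N$. The point $\phi_0(z_i)$ lies in $\Gamma_i$. The point $\phi_1(z_i)$ lies in $\lambda^{-N}\left(\tau(\Gamma_i)\cup\delta_i\right)\cup\Gamma_{i'}$, which is a path connected subset of $D\backslash L$ containing $z_{i'}$. This proves iii).
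\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
We first reduce to the case where $p$ is not post-critical. Only finitely many periodic points are post-critical, so there is a repelling periodic point $\widetilde p$ which is not. Let $\widetilde\lambda$ be its multiplier, let $\widetilde P$ be a Poincar\'e function at $\widetilde p$, and set $\widetilde L=\widetilde P^{-1}(K_f)$. Choose $w$ with $P(w)=\widetilde p$. Then $P'(w)\neq0$, so $\widetilde\lambda^n\xi^{-1}(L-w)\to\widetilde L$ for some $\xi\in\C\backslash\{0\}$ by Lemma \ref{diff}. We apply Section \ref{secpoints} with $f_t=g$, $a(t)=\Phi(Bw+t)$ and $Az=B(\xi z)$, so that $X=B(L-w)$ near $0$. By Lemma \ref{poincare}, Lemma \ref{nonflat} and Theorem \ref{main}, the hypothesis of the proposition holds at $\widetilde p$ with $B$ replaced by $z\mapsto B(\xi\zeta z)$. The latter map is complex linear if and only if $B$ is. We may therefore assume that $p$ is not post-critical, and use Lemma \ref{ifs}.

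For a word $\omega=i_1\cdots i_n$ in the letters $0$ and $1$, set $\phi_\omega=\phi_{i_1}\circ\cdots\circ\phi_{i_n}$. Fix an infinite word $i_1i_2\cdots$ which is not eventually periodic, and set $\chi_n=\phi_{i_1\cdots i_n}$. Let $v=G_g\circ\Phi\circ B$. Each function $v\circ\chi_n$ is positive on $D\backslash L$. By Lemma \ref{compact} b), applied to the finitely many paths from iii) in Lemma \ref{ifs}, there is a $\theta>0$ such that
$$
\min_E\, v\circ\chi_{n+1}\geq\theta\min_E\, v\circ\chi_n
$$
for all $n$. Hence $s_n=\sup_Dv\circ\chi_n$ is bounded below by a positive multiple of $\theta^n$, and $s_{n+1}\geq\frac\theta2s_n$ for infinitely many $n$. On the other hand $s_n\to0$, because $\chi_n(0)\in L$ and the diameter of $\chi_n(D)$ tends to $0$ by the Schwarz lemma.

For each large $n$ with $s_{n+1}\geq\frac\theta2s_n$, choose $m_n$ such that $1\leq(\deg g)^{m_n}s_n<\deg g$, and set
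$$
H_n=g^{m_n}\circ\Phi\circ B\circ\chi_n .
$$
These maps are of type $B$ and uniformly bounded on $D$, and $H_n^{-1}(K_g)=L\cap D$. Let $H$ be the limit of a subsequence. Then $H(L\cap D)\subseteq K_g$, while the maximum of $G_g\circ H$ on $\overline{D_0}$ is at least $\theta/2$. Thus $H$ is not constant, and the last part of Lemma \ref{compact} a) shows that $H^{-1}(K_g)=L\cap D$. By Lemma \ref{isolated} there are $n_1<n_2<\cdots$ such that $H_{n_r}=H$ for all $r$, and we may assume that $m_{n_r}$ is strictly increasing. With $\omega_r=i_{n_r+1}\cdots i_{n_{r+1}}$ and $k_r=m_{n_{r+1}}-m_{n_r}$ this means that
$$
g^{k_r}\circ H\circ\phi_{\omega_r}=H .
$$
Commuting words are powers of a common word. Since $\omega_1\omega_2\cdots$ is not periodic, there is an $r$ with $\omega_1\omega_r\neq\omega_r\omega_1$. Set $\alpha=\phi_{\omega_1\omega_r}$ and $\beta=\phi_{\omega_r\omega_1}$. The two words have the same length, so $\alpha$ and $\beta$ have disjoint images, and there are $a,b\geq1$ such that
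\begin{equation}\label{two}
f^a\circ P\circ\alpha=f^a\circ P\circ\beta=P,\qquad g^b\circ H\circ\alpha=g^b\circ H\circ\beta=H .
\end{equation}
Both $\alpha$ and $\beta$ have an attracting fixed point in $D_0$, and the two fixed points are different.

Suppose that $B$ is not complex linear, so that its Beltrami coefficient $\kappa$ is non-zero. Set $\chi=\chi_{n_1}$. The Beltrami coefficient of $H$ is $\kappa\overline{\chi'}/\chi'$, and by (\ref{two}) it is also $\kappa\overline{(\chi\circ\alpha)'}/(\chi\circ\alpha)'$. The holomorphic function $(\chi\circ\alpha)'/\chi'$ is therefore real, hence constant. Thus $\chi\circ\alpha=\widetilde\alpha\circ\chi$ for a complex affine map $\widetilde\alpha$, and in the same way $\chi\circ\beta=\widetilde\beta\circ\chi$. The entire function $P_1=f^{en_1}\circ P$ satisfies $P_1\circ\chi=P$, so (\ref{two}) gives
$$
f^a\circ P_1\circ\widetilde\alpha=f^a\circ P_1\circ\widetilde\beta=P_1
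$$
on $\chi(D)$, and then on $\C$. Since $L=P_1^{-1}(K_f)$, both $\widetilde\alpha$ and $\widetilde\beta$ map $L$ onto itself. They are contractions with different fixed points, so their commutator is a non-trivial translation. Conjugating it by powers of $\widetilde\alpha$, we get non-zero numbers $t_n\to0$ with $L+t_n=L$. By Lemma \ref{isolated}, applied to $(f,\id)$, we have $P(z+t_n)=P(z)$ for large $n$. This is impossible since $P'(0)\neq0$. Hence $B$ is complex linear, and $H$ is holomorphic.

Finally, set $U=P(D_0)$, $U'=P(\alpha(D_0)\cup\beta(D_0))$ and $h=H\circ(P|_{D_0})^{-1}$. By (\ref{two}) the map $f^a:U'\to U$ is two-to-one and has a repelling fixed point, and $h\circ f^a=g^b\circ h$ on $U'$. Theorem \ref{inou} gives an irreducible curve which is invariant under $f^a\times g^b$. It contains the graph of the non-constant map $h$, so it is neither horizontal nor vertical.
\end{proof}

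\subsection{Recognising the point and the polynomial}

Write $\overline g$ for the polynomial $z\mapsto\overline{g(\overline z)}$.

\begin{thm}\label{julia}
Let $f$ be a non-exceptional polynomial.
\begin{enumerate}
\item[a)] A point $x\in K_f$ is eventually mapped to a repelling cycle if and only if $K_f$ is asymptotically self-similar about $x$ with a limit model whose complement is non-empty and has finitely many components.
\item[b)] Let $p$ be a repelling periodic point of $f$ with multiplier $\lambda$, and let $L$ be the limit of $\lambda^n(K_f-p)$. Assume that $\lambda^nA^{-1}(K_g-q)\to L$ for a polynomial $g$ and a point $q$. Then $q$ is eventually mapped to a repelling cycle of $g$, and $f$ is intertwined with $g$ if $\det A>0$ and with $\overline g$ if $\det A<0$. Unless $J_g$ is contained in a circle, $A$ is conformal or anti-conformal.
\end{enumerate}
\end{thm}
\begin{proof}
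a) Assume that $f^m(x)$ is a repelling periodic point, with multiplier $\lambda$ and Poincar\'e function $P$. Write $f^m(x+t)=P(\xi(t)^e)$, where $\xi$ is a conformal germ fixing $0$. The set $\{z:\ P(z^e)\in K_f\}$ is invariant under an $e$-th root of $\lambda$, and its complement is non-empty with finitely many components by Lemma \ref{poincare}. By Lemma \ref{diff} a complex multiple of it is a limit model for $K_f$ at $x$. The converse follows from Lemma \ref{nonflat} and Theorem \ref{main}, with $f_t=f$, $a(t)=x+t$ and $A=\id$.

b) Note that $L=P^{-1}(K_f)$, where $P'(0)=1$, and that $q\in K_g$ since $0\in L$. Passing to $\overline g$ if necessary, we may assume that $\det A>0$. If $g$ were exceptional, $K_g$ would be a disk or a segment, and $L$ would be one of the sets excluded by Lemma \ref{cones}. So $g$ is non-exceptional.

Suppose that $J_g$ is contained in a circle. It is not the whole circle, so $K_g=J_g$, and $L$ lies in a line through $0$. Since $L\neq\{0\}$, the multiplier $\lambda$ is real, and $\lambda^n(K_g-q)\to A(L)$. We may then replace $A$ by the complex linear map which agrees with $A$ on that line.

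In all cases $(g,A)$ is now admissible. By Lemma \ref{poincare} and Lemma \ref{nonflat} we can apply Theorem \ref{main} with $f_t=g$ and $a(t)=q+t$. The remaining assertions follow from Proposition \ref{core} with $Bz=A(\zeta z)$.
\end{proof}

Since the repelling periodic points are dense in $J_f$, Lemma \ref{diff} gives the following.

\begin{cor}\label{c1}
Let $f$ and $g$ be polynomials with $f$ non-exceptional, and let $h:U\to V$ be a homeomorphism of open sets with $h(K_f\cap U)=K_g\cap V$. If $h$ has an invertible derivative at one repelling periodic point of $f$, then $f$ is intertwined with $g$ or with $\overline g$. This applies in particular when $h$ is a $C^1$-diffeomorphism and $U\cap J_f\neq\emptyset$.
\end{cor}

\section{The limit models of the Mandelbrot set}

Recall that $G_M(c)=G_{Q_c}(c)$, and that $Q_c$ is exceptional only for $c=0$ and $c=-2$. For $c\in M$ we use Section \ref{secpoints} with
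\begin{equation}\label{family}
f_t=Q_{c+t},\qquad a(t)=c+t ,
\end{equation}
so that $u(t)=G_M(c+t)$ and $X=M-c$ near $0$. When $c\in M\backslash\{0,-2\}$ the Julia set of $Q_c$ is connected, so by Fatou's theorem it is not contained in a circle. Hence $(Q_c,A)$ is admissible for every $A$.

\subsection{The converse to Tan Lei's theorem}

\begin{lemma}\label{interior}
Assume that $\lambda^nA^{-1}(M-c)\to L$, where $|\lambda|>1$ and $L$ is nowhere dense. Then $K_{Q_c}$ has no interior.
\end{lemma}
\begin{proof}
Otherwise, by Sullivan's theorem and the classification of periodic Fatou components, $Q_c$ has a cycle with a multiplier of modulus at most $1$. This multiplier continues to an algebraic function $\mu$ of the parameter, and $\mu$ is not constant because all cycles are repelling outside $M$. The Puiseux expansion of $\mu$ at $c$ shows that there is a truncated open sector with vertex $c$ on which a branch of $\mu$ has modulus less than $1$. This sector is contained in $M$, so $L$ contains an open sector, which is a contradiction.
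\end{proof}

\begin{thm}\label{converse}
For $c\in M$ the following are equivalent.
\begin{enumerate}
\item[a)] $c$ is a Misiurewicz point.
\item[b)] $M$ is asymptotically self-similar about $c$, and the limit model is nowhere dense with finitely many complementary components.
\item[c)] $M$ is asymptotically self-similar about $c$, the limit model is nowhere dense, and $t\mapsto G_M(c+t)$ is not flat.
\item[d)] There are $\lambda$ with $|\lambda|>1$ and numbers $\kappa_n>0$ such that $\kappa_nG_M(c+\lambda^{-n}z)$ converges locally uniformly on $\C$ to a non-zero function.
\end{enumerate}
\end{thm}
\begin{proof}
Assume a). Then $K_{Q_c}$ has no interior, so b) follows from Theorem \ref{tan} and Lemma \ref{poincare}. Theorem \ref{tan} also shows that $2^{l+nk}G_M(c+\lambda^{-n}z)$ converges to $G_{Q_c}(P(z))$, which is d).

For the remaining implications we may assume that $c\neq-2$, since $-2$ is a Misiurewicz point and d) implies that $G_M$ is not flat there. Each of b), c) and d) excludes $c=0$. If b) or c) holds, the family (\ref{family}) satisfies S1) with $A=\id$ by Lemma \ref{interior}. If d) holds, it satisfies S2). By Lemma \ref{nonflat} the function $u$ is not flat in any of the three cases; in particular b) implies c). By Theorem \ref{main} the critical value $c$ is eventually mapped to a repelling cycle, so a) holds.
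\end{proof}

\subsection{Intertwined quadratic polynomials}

The next proposition is known, cf.\ \cite{GKNY}, where intertwined unicritical polynomials are determined. We include a short proof of the case we need. It rests on the count of finite sets that are closed under non-critical preimages, as in \cite{GPRR} and in the treatment of exposed points in Section 4.2 of \cite{Th}.

\begin{prop}\label{quadratic}
Let $c,c'\neq-2$ be Misiurewicz points. If $f=Q_c$ and $g=Q_{c'}$ are intertwined, then $c=c'$.
\end{prop}
\begin{proof}
Let $Z$ be an irreducible curve, neither horizontal nor vertical, which is invariant under $f^a\times g^b$. Let $\pi_1,\pi_2$ be the projections of its normalisation, and let $h$ be the induced self-map of the normalisation. Then $2^a=\deg h=2^b$, so $a=b=n$, say. We claim that
\begin{equation}\label{claim}
\id\times g^n\ \text{is generically injective on}\ Z\quad\Rightarrow\quad\deg\pi_1=1 .
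\end{equation}
Indeed, the hypothesis implies that $h$ maps $\pi_1^{-1}(x)$ bijectively onto $\pi_1^{-1}(f^n(x))$ for all but finitely many $x$. When $f^n$ is univalent on a disk $V$, the proper map $h:\pi_1^{-1}(V)\to\pi_1^{-1}(f^n(V))$ is therefore biholomorphic. Let $S$ be the finite set of critical values of $\pi_1$ in $\C$. It follows that
\begin{equation}\label{restricted}
x\in S\ \Leftrightarrow\ f^n(x)\in S,\qquad\text{provided}\ (f^n)'(x)\neq0 .
\end{equation}
Let $y\in S$, and let $T$ be the set of points $x$ such that $f^k(x)=y$ and $(f^k)'(x)\neq0$ for some $k\geq0$. By (\ref{restricted}) the set $T$ is contained in $\bigcup_{i=0}^{n-1}f^{-i}(S)$, so it is finite. Each point of $T\backslash\{c\}$ has two preimages in $T$. Hence $2\,\#(T\backslash\{c\})\leq\#T$, which forces $c\in T$ and $\#T\leq2$. If $T=\{c,x\}$ with $x\neq c$, then $T=f^{-1}(x)$, so $x=-c=f(c)$ and $c\in\{0,-2\}$. Thus $T=\{c\}$, and we have shown that $S\subseteq\{c\}$. Since $0$ is not periodic, $(f^n)'(c)\neq0$ and $f^n(c)\neq c$, so $c\notin S$ by (\ref{restricted}). Hence $\pi_1$ is unramified over $\C$, and (\ref{claim}) follows. The same statement holds with the two factors interchanged.

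The curve $(\id\times g^n)(Z)$ is again invariant under $f^n\times g^n$, and its first projection has smaller degree unless the hypothesis of (\ref{claim}) holds. Choosing $Z$ with $\deg\pi_1$ minimal, we get a non-constant rational function $\pi$ with $\pi\circ f^n=g^n\circ\pi$. Take such a $\pi$ of least degree. It is not even, for otherwise $\pi=\pi_0\circ f$, and $\pi_0$ satisfies the same equation.

The map $f^n\times\id$ is generically injective on the graph of $\pi$. If not, L\"uroth's theorem gives a rational function $\eta$ of degree at least two through which both $f^n$ and $\pi$ factor. Then $\eta$ is totally ramified at $\infty$, and its local deck transformations at $\infty$ form a non-trivial subgroup of those of $f^n$. The latter group is cyclic of order $2^n$, and its only involution is $z\mapsto-z$. Hence $\eta$ is even, and so is $\pi$, which is a contradiction. It follows now from (\ref{claim}), with the factors interchanged, that $\deg\pi=1$.

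A M\"obius conjugacy between the non-exceptional polynomials $f^n$ and $g^n$ fixes $\infty$, and it fixes $0$ because both are centered. Thus $\pi(z)=\omega z$. The affine map $\widetilde\pi(z)=\omega^2(z-c)+c'$ satisfies $\widetilde\pi\circ f=g\circ\pi$, so it also conjugates $f^n$ to $g^n$. Therefore $c'=\omega^2c$ and $\widetilde\pi(z)=\omega^2z$. The same argument applied to $\widetilde\pi$ gives $c'=\omega^4c$. Hence $\omega^2=1$ and $c'=c$.
\end{proof}

\subsection{The limit model determines the point}

\begin{thm}\label{mandel}
Let $c$ be a Misiurewicz point, and let $\lambda$ and $L=P^{-1}(K_{Q_c})$ be as in Theorem \ref{tan}. Assume that
$$
\lambda^nA^{-1}(M-c')\to L
$$
for some $c'\in\C$. Then $c'=c$ if $\det A>0$, and $c'=\overline c$ if $\det A<0$. Unless $c=-2$, the map $A$ is conformal or anti-conformal.
\end{thm}
\begin{proof}
Since $M$ is symmetric about the real axis, we may assume that $\det A>0$. The set $L$ contains $0$, is nowhere dense and has finitely many complementary components. Hence $c'\in M$, and $K_{Q_{c'}}$ has no interior by Lemma \ref{interior}. In particular $c'\neq0$.

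By Theorem \ref{tan} the limit model of $M$ at $-2$ is a half-line. If $c'=-2$, it follows that $L$ is a half-line, and then $c=-2$ by Lemma \ref{cones}.

Assume that $c'\neq-2$. The family (\ref{family}) at $c'$ satisfies S1), so Lemma \ref{nonflat} and Theorem \ref{main} apply. Thus $c'$ is a Misiurewicz point, and $\Phi^{-1}(K_{Q_{c'}})=A(\zeta L)$ for a non-constant entire function $\Phi$. By Lemma \ref{cones} the set $L$ is not a half-line, so $c\neq-2$. By Proposition \ref{core} the map $A$ is complex linear, and $Q_c$ and $Q_{c'}$ are intertwined. Hence $c'=c$ by Proposition \ref{quadratic}.
\end{proof}

Combining this with Lemma \ref{diff}, we obtain the last of the results announced in the introduction.

\begin{cor}
Let $h:U\to V$ be a homeomorphism of open sets with $h(M\cap U)=M\cap V$. If $h$ has an invertible derivative at a Misiurewicz point $c\in U$, then $h(c)\in\{c,\overline c\}$.
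\end{cor}

\end{document}
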